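\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nota}{Notation}
\newtheorem*{out}{Structure of the paper}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\uu}{\mathfrak u}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[Genericity on fractals and applications]{Genericity on fractals and applications: Cantor sets of directions, random walks on moduli spaces and Eaton lenses}
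\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x$ be any translation surface and let $k$ be the rank of its orbit closure. We show that almost every direction on $x$, with respect to any doubling self-similar measure of dimension greater than $1-1/k$, is Birkhoff and Oseledets generic for the Teichm\"uller flow. In genus two this covers the middle-third Cantor set. The proof goes through a measure classification: the ergodic stationary measures of the associated finitely supported random walk are affine. The main new tool is an upper bound for the Furstenberg entropy of a stationary measure on a stratum. It also shows that a non-elementary finitely supported random walk on $SL_2(\R)$ whose Furstenberg measure has dimension one acts stiffly on every stratum. An application to periodic arrays of Eaton lenses is included.
\end{abstract}

\maketitle

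\section{Introduction}

A billiard table or an array of lenses gives rise to a family of translation surfaces which is negligible in moduli space. To study it by renormalization one has to know that the conclusions of the Birkhoff and Oseledets theorems survive on such a family. Chaika and Eskin \cite{CE} proved this for Lebesgue almost every direction on every surface. Fr\k{a}czek, Shi and Ulcigrai \cite{FSU} proved it along curves of double covers of tori, and drew attention to the problem of deciding which other families consist mostly of generic points.

In both works the parameter is distributed according to Lebesgue measure. The translation invariance of this measure makes every limit of orbit averages invariant under the horocycle flow, and measure rigidity then applies. Here we treat parameters distributed according to a \emph{singular} measure, for which no such invariance is available at the outset. Our main results, stated in \S~\ref{sec:results}, give Birkhoff and Oseledets genericity for self-similar measures on horocycles in every stratum, under an explicit lower bound on the dimension. We begin with three consequences.

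\subsection{Directions with a missing digit}
Fix a base $b\ge3$ and remove one of its digits. Choosing the remaining digits independently and uniformly gives a probability measure $\kappa_b$ on a Cantor set of dimension $\log(b-1)/\log b$. The middle-third Cantor set is an example with $b=3$. Call the direction $(-s,1)$ \emph{generic} on a translation surface $x$ if the surface $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)x$, on which this direction is vertical, is Birkhoff and Oseledets generic in the $SL_2(\R)$-orbit closure of $x$.

\begin{thm}\label{thm:digits}
On every translation surface of genus less than $b$, the direction $(-s,1)$ is generic for $\kappa_b$-almost every $s$.
\end{thm}

Veech \cite{Ve} showed that $\kappa_b$-almost every direction is uniquely ergodic, and Minsky and Weiss \cite{MW1,MW2} obtained quantitative recurrence. By \cite{AAEKMU}, the directions whose averages miss the expected value by a fixed amount form a set of dimension less than one. That bound deteriorates as the amount tends to zero, so it gives no genericity on a fixed Cantor set. For tori, Birkhoff genericity is a theorem of Simmons and Weiss \cite{SW}; see \cite{PSS,BHZ} for further results on homogeneous spaces. We know of no earlier result of this kind for an orbit closure of rank at least two.

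\subsection{Random walks on moduli spaces}
Let $\mu$ be a probability measure on $SL_2(\R)$. A probability measure $\nu$ on a stratum is \emph{stationary} if $\mu*\nu=\nu$. Eskin and Mirzakhani \cite{EM} classified stationary measures for absolutely continuous, rotation invariant, compactly supported $\mu$. On homogeneous spaces, Benoist and Quint \cite{BQ1} treated finitely supported $\mu$ as well. We obtain an analogue on strata for a class of such measures. If the support of $\mu$ is finite and generates a non-elementary group, then a random product $g_n\cdots g_1$ contracts a unique line of $\R^2$. We call the law of this line the \emph{Furstenberg measure}.

\begin{thm}\label{thm:stiff}
Let $\mu$ be finitely supported and non-elementary, with Furstenberg measure of dimension one. Then every $\mu$-stationary probability measure on a stratum is invariant under the support of $\mu$. If the support generates a dense subgroup, every ergodic stationary measure is affine.
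\end{thm}

Measures $\mu$ satisfying the hypothesis were constructed by Bourgain \cite{Bo}, and many more are provided by Hochman and Solomyak \cite{HSo}. Theorem~\ref{thm:class} below gives the same classification for upper triangular walks, with a weaker requirement on the dimension.

\subsection{Sheared arrays of Eaton lenses}
An Eaton lens is a disc which reverses the direction of every light ray entering it. Let $L(\Lambda,R)$ be the array of lenses of radius $R$ centred at the points of a unimodular lattice $\Lambda$. The pair $(\Lambda,R)$ is \emph{admissible} if the lenses are disjoint. A direction is \emph{trapped} if the rays in that direction remain in parallel bands of bounded width. In \cite{FSU} the lattice is rotated by a Lebesgue typical angle. We shear it by an amount taken from a fractal, which may have arbitrarily small dimension. Self-similar measures are defined in \S~\ref{sec:generic}.

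\begin{thm}\label{thm:eaton}
Put $\Lambda_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\Lambda$. Let $\kappa$ be a doubling self-similar measure such that $(\Lambda_s,R)$ is admissible for all $s$ in its support. Then the vertical direction is trapped in $L(\Lambda_s,R)$ for $\kappa$-almost every $s$.
\end{thm}

\subsection{Outline and structure of the paper}
As in \cite{SW}, a geodesic starting from a typical point of a self-similar measure $\kappa$ follows a finitely supported random walk. The essential point is to show that a stationary measure $\nu$ of this walk is horocycle invariant.

Two nearby points moved by the same random word separate along a horocycle, unless their displacement is almost symplectically orthogonal to the $SL_2(\R)$-orbit. A short form of the exponential drift argument of \cite{BQ1} therefore leaves two possibilities. Either $\nu$ is horocycle invariant, or it is infinitesimally tangent to the sum of the horocycle direction and the directions orthogonal to the orbit.

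The second possibility has no counterpart on quotients of $SL_2(\R)$. We exclude it by an entropy count, which avoids the inductive construction of extra invariance used in \cite{EM,BEFR}. In that case the entropy of $\kappa$ must be paid for by contraction of volume on some subspace orthogonal to the orbit. Such contraction forces a positive harmonic function on the Teichm\"uller disc to grow quickly at $\kappa$-almost every boundary point. This is impossible when $\dim\kappa>1-1/k$.

\begin{out}
Section~\ref{sec:results} contains background and the main statements, and \S~\ref{sec:appl} derives the three theorems above. The entropy bound is proved in \S~\ref{sec:entropy} and the classification of stationary measures in \S~\ref{sec:class}. Birkhoff and Oseledets genericity are proved in \S~\ref{sec:birk} and \S~\ref{sec:osel}.
\end{out}

\section{Results on genericity along fractals}\label{sec:results}

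\begin{nota}
Let $G=SL_2(\R)$, $a_t=\operatorname{diag}(e^t,e^{-t})$ and $u(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. Let $U=\{u(s)\}$, with Lie algebra $\uu$. Shannon entropy and mutual information are denoted by $\sH$ and $\sI$. The normalized restriction of a measure $\nu$ to a set $E$ is $\nu_E$. For a probability measure $\kappa$ on $\R$, $\dim\kappa$ is the essential infimum of its lower local dimension.
\end{nota}

\subsection{Background material on translation surfaces}
Let $\cH$ be a stratum of unit area translation surfaces $x=(S,\omega)$ with singular set $\Sigma$. We replace $\cH$ by a finite cover which is a manifold and on which the singularities are labelled; all our statements descend from such a cover. Period coordinates send $x$ to $(\Re\omega,\Im\omega)\in\R^2\otimes H^1(S,\Sigma;\R)$. Cohomology groups along a $G$-orbit are identified by parallel transport, so that the derivative $Dg$ of $g\in G$ acts on the factor $\R^2$. The kernel of the projection $\pi:H^1(S,\Sigma;\R)\to H^1(S;\R)$ has trivial monodromy. Let $H^0_x$ consist of the classes $v$ for which $\pi(v)$ is symplectically orthogonal to $\Re\omega$ and $\Im\omega$.

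We use the following known facts.
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item \cite{EM,EMM} Every $G$-orbit closure is an affine invariant submanifold $\cM$, and carries an ergodic $G$-invariant \emph{affine} probability measure $\nu_\cM$. There are countably many such $\cM$, and every closed invariant set is a finite union of them. Every probability measure invariant under $U$ and $\{a_t\}$ is a convex combination of affine measures.
\item Let $\cM^\circ$ be the complement in $\cM$ of its self-intersections. The set $\cM\setminus\cM^\circ$ is a finite union of affine invariant submanifolds of smaller dimension. Near $x\in\cM^\circ$, the cone over $\cM$ is an open subset of a linear space $V_x=\R^2\otimes T_x$. The space $\pi(T_x)$ is symplectic \cite{AEM}. Half its dimension is the \emph{rank} of $\cM$. The rank is at most the genus and does not increase on passing to a submanifold.
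\item \cite{AGY} The formula $\|v\|_x=\sup_\gamma|v(\gamma)|/|\omega(\gamma)|$, with $\gamma$ ranging over saddle connections, defines a continuous norm. An element $g\in G$ changes the norm of a real class by a factor at most $\|g\|$, and $\|Dg\|\le\|g\|^2$. The Hodge norm on $H^1(S;\R)$ also changes by a factor at most $\|g\|$.
\item \cite{Fo} For every $a_t$-invariant probability measure, the Lyapunov exponents of the Kontsevich--Zorich cocycle on $H^0$ lie in $(-1,1)$.
\item \cite{Fi} A $\nu_\cM$-measurable $G$-invariant subbundle of an exterior power of the Hodge bundle has an invariant complement, and agrees almost everywhere with a continuous invariant subbundle over $\cM^\circ$.
\end{enumerate}
With $T^0_x=T_x\cap H^0_x$ and $V^0_x=\R^2\otimes T^0_x$, there is a continuous invariant splitting
\begin{equation}\label{eq:split}
V_x=\mathfrak{gl}_2\,x\oplus V_x^0,
\end{equation}
and $Dg$ acts on the first summand by $\operatorname{Ad}(g)$.

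\subsection{Birkhoff and Oseledets genericity}\label{sec:generic}
A point $y\in\cM$ is \emph{Birkhoff generic} if $\frac1T\int_0^T\psi(a_ty)\,dt\to\int\psi\,d\nu_\cM$ for every $\psi\in C_c(\cH)$. It is \emph{Oseledets generic} if, on every continuous $G$-invariant subbundle of the Hodge bundle, the singular values of the Kontsevich--Zorich cocycle along $a_ty$ grow at the rates given by the Lyapunov exponents of $\nu_\cM$. Singular values are taken for the Hodge norm.

Let $\phi_i(s)=\rho_is+b_i$, $i\in I$, be finitely many maps with $0<\rho_i<1$ and without a common fixed point. Given weights $p_i>0$ with sum one, the associated \emph{self-similar measure} is the probability measure satisfying $\kappa=\sum p_i(\phi_i)_*\kappa$. It has no atoms and has positive dimension. It is \emph{doubling} if $\kappa(B(s,2r))\le C\kappa(B(s,r))$ for all $r>0$ and all $s$ in its support. This holds under strong separation, and for the natural Hausdorff measure under the open set condition.

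\begin{thm}\label{thm:birk}
Let $x\in\cH$ and let $\cM=\overline{Gx}$ have rank $k$. If $\kappa$ is a doubling self-similar measure with $\dim\kappa>1-1/k$, then $u(s)x$ is Birkhoff generic in $\cM$ for $\kappa$-almost every $s$.
\end{thm}

\begin{thm}\label{thm:osel}
Under the same assumptions, $u(s)x$ is Oseledets generic in $\cM$ for $\kappa$-almost every $s$.
\end{thm}

\begin{rem}
For $k=1$ the condition on the dimension always holds. For $k\ge2$ we do not know whether it can be removed. Doubling is used only to prevent escape of mass, in Lemma~\ref{lem:tight}.
\end{rem}

\subsection{Stationary measures}
Let $\mu=\sum_{i\in I}p_i\delta_{g_i}$, and let $\PP$ be the Bernoulli measure on sequences $f\in I^\N$. For a word $w=(w_1,\dots,w_n)$ put $g_w=g_{w_n}\cdots g_{w_1}$ and $p_w=\prod p_{w_j}$. Write $f|n$ for the first $n$ letters of $f$, $f^{(n)}$ for the rest of $f$, and $x_n=g_{f|n}x$.

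Assume that $\chi=\lim\frac1n\log\|g_{f|n}\|$ is positive, and that the law of the contracted line has no atoms. Write this line as $\R(-s(f),1)$ and let $\kappa$ be the law of $s(f)$. Then almost surely
\begin{equation}\label{eq:track}
\|g_{f|n}\,(a_{\chi n}u(s(f)))^{-1}\|=e^{o(n)}.
\end{equation}
The \emph{Furstenberg entropy} of a stationary measure $\nu$ is
\[
h(\nu)=\int J\,d(\nu\otimes\PP),\qquad J(x,f)=\log\frac{d(g_{f_1})_*\nu}{d\nu}(g_{f_1}x).
\]
The function $J$ is integrable because $p_i(g_i)_*\nu\le\nu$. We have $h(\nu)\ge0$, with equality exactly when every $g_i$ preserves $\nu$.

\begin{thm}\label{thm:entropy}
If $\nu$ is an ergodic $\mu$-stationary probability measure on an affine invariant submanifold of rank $k$, then
\[
h(\nu)\le2\chi(k-1)(1-\dim\kappa).
\]
\end{thm}

The \emph{walk attached to a self-similar measure} is given by $g_i=a_{t_i}u(b_i)$, where $e^{-2t_i}=\rho_i$. Put $T_w=\sum t_{w_j}$, $\phi_w=\phi_{w_1}\circ\dots\circ\phi_{w_n}$ and $s_w=\phi_w(0)$. Then $\chi=\sum p_it_i$ and $s(f)=\lim s_{f|n}$. The law of $s(f)$ is the given self-similar measure, and
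\begin{equation}\label{eq:code}
g_w=a_{T_w}u(s_w),\qquad u(s(f^{(n)}))\,g_{f|n}=a_{T_{f|n}}u(s(f)).
\end{equation}

\begin{thm}\label{thm:class}
Let $\cM$ have rank $k$, and let $\kappa$ be any self-similar measure with $\dim\kappa>1-1/k$. Then every ergodic stationary probability measure of the attached walk on $\cM$ is affine.
\end{thm}

\section{Proofs of the applications}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:digits}]
The measure $\kappa_b$ is self-similar and doubling, and
\[
1-\dim\kappa_b<\frac1{(b-1)\log b}<\frac1{b-1}.
\]
The rank is at most $b-1$, so Theorems~\ref{thm:birk} and~\ref{thm:osel} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
By Furstenberg's theorem, $\chi>0$ and $\kappa$ has no atoms. Theorem~\ref{thm:entropy} shows that every ergodic stationary measure has zero entropy, hence is invariant. The stabilizer of a measure is closed, so the last assertion follows from (A).
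\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eaton}]
Let $M(\Lambda,R)$ consist of two copies of $\R^2/\Lambda$ glued along a horizontal slit of length $2R$. By the reduction in \cite[\S~4]{FSU}, the vertical direction is trapped whenever $M(\Lambda,R)$ is Birkhoff and Oseledets generic in its orbit closure. This orbit closure consists of branched covers of tori, so it has rank one. Fix $s_0$ in the support of $\kappa$. Shears fix the slit, so $M(\Lambda_s,R)=u(s-s_0)M(\Lambda_{s_0},R)$. Now apply Theorems~\ref{thm:birk} and~\ref{thm:osel}.
\end{proof}

\section{Proof of the entropy bound}\label{sec:entropy}

\subsection{Outline of the proof}
We assign to almost every point $x$ and every subspace $W$ a number $r_x(W)$, the dimension of $\nu$ along $W$. We bound $h(\nu)$ in terms of the values of $r_x$ on the Oseledets filtration. Since $r_x$ does not depend on the future of the walk, this reduces the problem to the growth of volume on fixed subspaces, which Hodge theory controls.

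The relation between entropy, dimension and exponents goes back to Ledrappier \cite{Le}. Averaging entropy over scales follows Hochman and Shmerkin \cite{HSh}. The reduction to fixed subspaces is of Brascamp--Lieb type \cite{BCCT}, and submodularity is used for random walks on homogeneous spaces by B\'enard and He \cite{BH}.

Fix an ergodic stationary measure $\nu$ on $\cM$ and put $h=h(\nu)$. Replacing $\cM$ by a smaller submanifold if necessary, we assume $\nu(\cM^\circ)=1$. The map $\Theta(x,f)=(g_{f_1}x,f^{(1)})$ preserves $\nu\otimes\PP$ and is ergodic. Choose a small convex period chart $O$ of the cone over $\cM^\circ$, and a compact set $A\subset O\cap\cH$ with $\nu(A)>0$. We regard $O$ as a subset of a Euclidean space $V$, identified with $V_x$ for $x\in O$.

\subsection{Dimension along a subspace}
By a \emph{body} we mean a symmetric convex body in $V$. Let $B_0$ be the ball of diameter one. For each body $B$, choose a tiling $\cP_B$ by translates of a parallelepiped which is contained in $B$ and comparable to $B$ up to a factor depending only on $\dim V$. Let $\sH(m,\delta B)$ be the entropy of a probability measure $m$ with respect to $\delta\cP_B$. Fix a non-principal ultrafilter on $\N$. For a bounded function $\psi(\delta)$, let $\Lim\psi$ be the limit of $\frac1N\int_0^N\psi(e^{-\tau})\,d\tau$ along this ultrafilter.

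\begin{lem}\label{lem:F}
There are measurable functions $D(x)\in[0,\dim V]$ and $F_x(B)$ on $A$ such that
\begin{equation}\label{eq:F}
\int F_x(B)\,d\nu_E(x)=\Lim\big(\sH(\nu_E,\delta B)-\sH(\nu_E,\delta B_0)\big)+O(1)
\end{equation}
for all $B$ and all $E\subset A$ of positive measure. For almost every $x$ we have $F_x(B_0)=O(1)$, and for all bodies $B,B'$ and all $a\in\R$,
\begin{enumerate}[label=(F\arabic*)]
\item $-O(1)\le F_x(B')-F_x(B)\le\log(\vol B/\vol B')+O(1)$ if $B'\subset B$;
\item $F_x(B\cap B')+F_x(B+B')\le F_x(B)+F_x(B')+O(1)$;
\item $F_x(e^{-a}B)=F_x(B)+aD(x)+O(1)$.
\end{enumerate}
The implied constants depend only on $\dim V$.
\end{lem}

\begin{proof}
Suppose $E=E_1\sqcup E_2$. The difference $\sH(\nu_E,\delta B)-\sum_i\nu_E(E_i)\sH(\nu_{E_i},\delta B)$ is the mutual information of $\delta\cP_B$ and $\{E_1,E_2\}$. As $\delta\to0$ it tends to the entropy of $\{E_1,E_2\}$, which does not depend on $B$. Hence the generalized limit in \eqref{eq:F}, multiplied by $\nu(E)$, is additive in $E$. It is bounded by $C_B\nu(E)$, so it has a bounded density $F_x(B)$. In the same way, let $D$ be the density of $\nu(E)$ times the ultralimit of $\sH(\nu_E,e^{-N}B_0)/N$.

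It suffices to check the three properties after integration over an arbitrary $E$. Property (F1) follows by counting the tiles of one tiling that meet a tile of the other. For (F2), note that $\delta\cP_B\vee\delta\cP_{B'}$ determines $\delta\cP_{B\cap B'}$ up to boundedly many choices. Each of $\delta\cP_B$ and $\delta\cP_{B'}$ determines $\delta\cP_{B+B'}$ in the same sense. So (F2) is the submodularity of entropy. Property (F3) follows because the average over $\tau\in[0,N]$ telescopes.

To obtain a single null set, make this construction for a countable family of bodies which approximates every body within a factor two. Then define $F_x(B)$ by using the first member of the family that approximates $B$. Only countably many inequalities are involved, after rounding $a$ to an integer.
\end{proof}

Call a function $r$ on the subspaces of a vector space a \emph{dimension function} if it is non-decreasing, $0\le r(W)\le\dim W$, and
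\begin{equation}\label{eq:super}
r(W)+r(W')\le r(W\cap W')+r(W+W').
\end{equation}
For $W\subset V$ and $R\ge0$ put $B_{W,R}=(B_0\cap W)+e^{-R}B_0$.

\begin{lem}\label{lem:r}
For almost every $x\in A$, the limit
\[
r_x(W)=D(x)-\lim_{R\to\infty}F_x(B_{W,R})/R
\]
exists for every $W$ and defines a dimension function with $r_x(V)=D(x)$. Moreover, let $V_1\subset\dots\subset V_m=V$ be a flag, let $\tau_1<\dots<\tau_m$, and put $E_t=\sum_je^{-t\tau_j}(B_0\cap V_j)$. Then
\begin{equation}\label{eq:flag}
\liminf_{t\to\infty}\frac{F_x(E_t)}t\ge\tau_mr_x(V)-\sum_{j<m}(\tau_{j+1}-\tau_j)\,r_x(V_j).
\end{equation}
\end{lem}

\begin{proof}
By (F1), replacing a body by a comparable one changes $F_x$ by a bounded amount. The intersection and the sum of $B_{W,R+R'}$ and $e^{-R}B_0$ are comparable to $e^{-R}B_{W,R'}$ and $B_{W,R}$. By (F2) and (F3), the function $R\mapsto F_x(B_{W,R})$ is therefore superadditive up to a constant, and the limit exists.

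Monotonicity and the bounds on $r_x$ follow from (F1) and (F3). The intersection and the sum of $B_{W,R}$ and $B_{W',R}$ are comparable to $B_{W\cap W',R}$ and $B_{W+W',R}$, uniformly in $R$. Thus (F2) gives \eqref{eq:super}.

Finally, put $E^j=E_t\cap e^{-t\tau_j}B_0$. The intersection of $E^j$ with $e^{-t\tau_{j+1}}B_0$ is $E^{j+1}$, and their sum is comparable to $e^{-t\tau_j}B_{V_j,t(\tau_{j+1}-\tau_j)}$. Hence
\[
F_x(E^j)-F_x(E^{j+1})\ge-t(\tau_{j+1}-\tau_j)\,r_x(V_j)-o(t).
\]
Add these inequalities. Since $E^1$ is comparable to $E_t$ and $E^m=e^{-t\tau_m}B_0$, we get \eqref{eq:flag}.
\end{proof}

The next lemma is a form of the Harder--Narasimhan filtration.

\begin{lem}\label{lem:HN}
Let $r$ be a dimension function on a space $E$. There are finitely many subspaces $W_j$ and numbers $c_j\ge0$ with $\sum c_j\le1$ such that $r(W)\le\sum_jc_j\dim(W\cap W_j)$ for all $W$, with equality for $W=E$.
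\end{lem}

\begin{proof}
Let $\rho=\sup_{W\ne0}r(W)/\dim W$. We prove the statement with $\sum c_j=\rho$ by induction on $\dim E$, taking $\rho=0$ when $E=0$.

First, the supremum is attained. Let $m$ be the largest dimension in which $r(W)$ comes arbitrarily close to $\rho\dim W$. If two distinct subspaces of dimension $m$ are within $\varepsilon$ of this bound, then by \eqref{eq:super} their sum is within $2\varepsilon$ of its own bound. For small $\varepsilon$ this contradicts the choice of $m$. So a single subspace $W_0$ is within every $\varepsilon$, and $r(W_0)=\rho\dim W_0$.

The formula $r'(W/W_0)=r(W)-r(W_0)$ defines a dimension function on $E/W_0$, with $\rho'\le\rho$. Let $W_j\supset W_0$ and $c_j$, $j\ge1$, be given by induction. By \eqref{eq:super},
\[
r(W)\le\rho\dim(W\cap W_0)+\sum_{j\ge1}c_j\big(\dim(W\cap W_j)-\dim(W\cap W_0)\big),
\]
with equality for $W=E$. Put $c_0=\rho-\rho'$.
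\end{proof}

\subsection{Entropy and exponents}
We divide all Lyapunov exponents of the walk by $\chi$. By (C), those of $Dg_{f|n}$ lie in $[-2,2]$, and those on $H^1(S,\Sigma;\R)$ lie in $[-1,1]$. Let $V^{\le\tau}$ be the Oseledets space of vectors with exponent at most $\tau$ at $(x,f)$. For a subspace $W$, let $e(W)$ be the growth rate of volume on $W$. It is the sum of the exponents of the filtration induced on $W$, so
\begin{equation}\label{eq:e}
e(W)=2\dim W-\int_{-2}^2\dim(W\cap V^{\le\tau})\,d\tau.
\end{equation}
We use the notation $e(\cdot)$ for subspaces of cohomology as well. Put
\[
\Psi(x,f)=2r_x(V)-\int_{-2}^2r_x(V^{\le\tau})\,d\tau.
\]

\begin{prop}\label{prop:ent}
$h\le-\chi\int\Psi\,d(\nu_A\otimes\PP)$.
\end{prop}

\begin{proof}
Let $(x,f)$ have law $\nu_A\otimes\PP$. Let $N_n$ be the time of the $n$-th return of the walk to $A$, and put $w=f|N_n$ and $x'=g_wx$. Then $x'$ has law $\nu_A$. Also $N_n/n\to1/\nu(A)$, almost surely and in $L^1$.

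In the chart $O$, the germ of $g_w$ at $x$ is a linear map $\Phi$. It is the tensor product of $g_w$ and the restriction of an integral matrix. By (C), this matrix and its inverse have norm $e^{O(N_n)}$. Hence the discrete random variable $\xi=(w,\Phi)$ has finite entropy.

The event that $\xi$ takes a given value $(w,\Phi)$ says that $f$ begins with $w$ and that $x$ lies in a certain set $A_\xi\subset A$. The conditional probability of the observed value of $\xi$ is therefore $p_w$ given $x$, and $p_w\frac{d(g_w)_*\nu}{d\nu}(x')$ given $x'$. By the chain rule and Kac's formula,
\[
\sH(\xi\mid x)-\sH(\xi\mid x')=\EE\sum_{j<N_n}J\circ\Theta^j=\frac{nh}{\nu(A)}.
\]
Let $[x]_\delta$ be the tile of $\delta\cP_{B_0}$ containing $x$. Since $x$ and $x'$ have the same law, as $\delta\to0$ we get
\[
\sH([x']_\delta\mid\xi)-\sH([x]_\delta\mid\xi)=\sH(\xi\mid[x']_\delta)-\sH(\xi\mid[x]_\delta)\longrightarrow-\frac{nh}{\nu(A)}.
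\]
The left side equals
\[
\EE\big[\sH(\nu_{A_\xi},\delta\Phi^{-1}B_0)-\sH(\nu_{A_\xi},\delta B_0)\big]+O(1).
\]
The bracket is $O(N_n)$ uniformly in $\delta$, so $\Lim$ can be exchanged with the sum over the values of $\xi$. By \eqref{eq:F},
\begin{equation}\label{eq:EF}
\EE\,F_x(\Phi^{-1}B_0)=-nh/\nu(A)+O(1).
\end{equation}

By the Oseledets theorem, $\Phi^{-1}B_0$ lies within a factor $e^{o(n)}$ of the body $E_t$ of Lemma~\ref{lem:r} built from the Oseledets filtration, with $t=\chi N_n$. So \eqref{eq:flag} gives $\liminf F_x(\Phi^{-1}B_0)/n\ge\chi\Psi/\nu(A)$. These quotients are $O(N_n/n)$, hence uniformly integrable. Divide \eqref{eq:EF} by $n$ and apply Fatou's lemma.
\end{proof}

\subsection{Contraction of volume}
For Lebesgue measure, the next lemma reflects the subharmonicity underlying the Kontsevich--Forni formula \cite{Fo}. For singular measures we use the positivity of the period matrix.

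\begin{lem}\label{lem:hodge}
For $\nu$-almost every $x$ and every subspace $W\subset V^0_x$,
\[
e(W)\ge-2(k-1)(1-\dim\kappa)\quad\text{for $\PP$-almost every $f$}.
\]
\end{lem}

\begin{proof}
Take $x$ such that, for almost every $f$, the Oseledets theorem holds at $(x,f)$ and the walk returns infinitely often to a compact set. Growth rates can be computed along these returns, where all continuous norms are comparable. Write $s=s(f)$.

\smallskip
\noindent\textbf{Step 1: Reduction to a subspace of cohomology.} Put
\[
K_s=\{\beta:(-s\beta,\beta)\in W\},\qquad L_s=\{\alpha+s\beta:(\alpha,\beta)\in W\}.
\]
The line $\R(-s,1)$ has exponent $-1$, and the quotient of $\R^2$ by it has exponent $1$. Therefore
\[
e(W)\ge\big(e(K_s)-\dim K_s\big)+\big(e(L_s)+\dim L_s\big).
\]
Let $L\subset T_x^0$ be the smallest subspace containing $K_s$ for $\kappa$-almost every $s$. It is spanned by finitely many of the spaces $K_{s'}$, and $K_{s'}\subset L_s$ whenever $s\ne s'$. Since $\kappa$ has no atoms, $K_s\subset L\subset L_s$ almost surely. The exponents on $T^0$ lie in $[-1,1]$, so
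\[
e(K_s)\ge e(L)-\dim(L/K_s),\qquad e(L_s)\ge e(L)-\dim(L_s/L).
\]
Hence $e(W)\ge2e(L)$.

\smallskip
\noindent\textbf{Step 2: Reduction to an isotropic subspace.}
Since $\ker\pi$ has trivial monodromy, $e(L)\ge e(\pi L)$. Let $L'$ be the radical of the intersection form on $\pi L$. This form is non-degenerate on $\pi L/L'$, and is bounded there by the product of the quotient Hodge norms. The volume of a fixed basis of $\pi L/L'$ is therefore bounded below, and $e(\pi L)\ge e(L')$. The space $L'$ is isotropic in the symplectic space $\pi(T_x^0)$, so $j=\dim L'\le k-1$.

\smallskip
\noindent\textbf{Step 3: Positive harmonic functions.}
The Riemann surface underlying $a_tu(s)x$ depends holomorphically on $z=s+iy$, where $y=e^{-2t}$. Extend a basis $v_1,\dots,v_j$ of $L'$ to a basis of a Lagrangian, and then to a real symplectic basis. The corresponding period matrix $\Pi(z)$ is holomorphic, and $Y=\Im\Pi$ is positive definite. The Hodge Gram matrix of the Lagrangian basis is $Y^{-1}$. By the Schur complement formula and Hadamard's inequality,
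\[
\|v_1\wedge\dots\wedge v_j\|_z^2\ge\prod_{l\le j}Y_{ll}(z)^{-1}.
\]

Each $Y_{ll}$ is a positive harmonic function. Up to a multiple of $y$, it is the Poisson integral of a Radon measure $m$ on $\R$. By the Besicovitch differentiation theorem, for $\kappa$-almost every $s$,
\[
m(B(s,r))\le C_s\kappa(B(s,r))\le r^{\dim\kappa-o(1)}\quad\text{as }r\to0.
\]
Summing the Poisson kernel over dyadic annuli gives $Y_{ll}(s+iy)\le y^{\dim\kappa-1-o(1)}$. Together with \eqref{eq:track}, this shows that $e(L')\ge-j(1-\dim\kappa)$.
\end{proof}

Apply Lemma~\ref{lem:HN} to the restriction of $r_x$ to $V^0_x$. The subspaces $W_j$ do not depend on $f$. By \eqref{eq:e} and Lemma~\ref{lem:hodge}, for almost every $(x,f)$,
\begin{equation}\label{eq:psi0}
\Psi^0:=2r_x(V_x^0)-\int_{-2}^2r_x(V^0_x\cap V^{\le\tau})\,d\tau\ge\sum_jc_je(W_j)\ge-2(k-1)(1-\dim\kappa).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
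The formula $r'(W)=r_x(Wx\oplus V_x^0)-r_x(V^0_x)$ defines a dimension function on $\mathfrak{gl}_2$; the bound $r'(W)\le\dim W$ follows from (F1). Define $\Psi'$ from $r'$ as $\Psi$ was defined from $r_x$. By \eqref{eq:super} we have $\Psi\ge\Psi^0+\Psi'$.

The exponents on $\mathfrak{gl}_2$ are $-2,0,0,2$. The proper subspaces in the filtration are a nilpotent line $\mathfrak n_s$ and its orthogonal $\mathfrak n_s^\perp$ for the trace form. A subspace $W$ can have $e(W)<0$ only if $\mathfrak n_s\subset W\subset\mathfrak n_s^\perp$. This happens for at most one $s$, since distinct nilpotent lines are not orthogonal. So Lemma~\ref{lem:HN} gives $\Psi'\ge0$ almost surely. The theorem follows from \eqref{eq:psi0} and Proposition~\ref{prop:ent}.
\end{proof}

\section{Classification of stationary measures}\label{sec:class}

From now on $\mu$ is the walk attached to a self-similar measure $\kappa$. By \eqref{eq:code}, for any stationary probability measure $\nu$ the formula
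\begin{equation}\label{eq:susp}
\int\psi\,d\bar\nu=\frac1\chi\int\!\!\int_0^{t_{f_1}}\psi\big(a_\tau u(s(f))x\big)\,d\tau\,d(\nu\otimes\PP)
\end{equation}
defines an $a_t$-invariant probability measure $\bar\nu$. By (D), the exponents of the walk on $H^0$ therefore lie in $(-1,1)$.

In this section $\nu$ is ergodic, and we keep the notation of \S~\ref{sec:entropy}. Put $Z_x=\uu x\oplus V_x^0$.

\subsection{Unipotent invariance or tangency}
The next proposition is an exponential drift argument in the spirit of \cite{BQ1,SW}. Its particular feature is that it compares futures which differ only by a permutation of their first three letters.

\begin{prop}\label{prop:drift}
Suppose that $\nu$ is not $U$-invariant, and let $\varepsilon>0$. For every sufficiently small $\delta$ there is a set $A^\delta\subset A$ with $\nu(A\setminus A^\delta)<\varepsilon$ such that
\[
x,x'\in A^\delta,\quad|x'-x|\le\delta\quad\Longrightarrow\quad\dist(x'-x,Z_x)\le\varepsilon\delta.
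\]
\end{prop}

\begin{proof}
\textbf{Step 1: Leafwise measures.}
For a past $q\in I^\N$ let $\nu_q=\lim(g_{q_1}\cdots g_{q_n})_*\nu$, and put $\lambda=\int\delta_q\otimes\nu_q\,d\PP(q)$. A word $w$ of length $n$ acts by $w\cdot(q,x)=(w_n\dots w_1q,\,g_wx)$. Applying random letters defines a Markov chain for which $\lambda$ is stationary and ergodic. Moreover, $p_w\,w_*\lambda$ is the restriction of $\lambda$ to the pasts beginning with $w_n\dots w_1$.

Let $\sigma(q,x)$ be the leafwise measure of $\nu_q$ at $x$ along $U\cong\R$. It is a Radon measure defined up to a scalar; see \cite[\S~4]{BQ1}. On a conull set it has the following properties:
\begin{enumerate}[label=(\roman*)]
\item $\sigma(q,x)$ is the translate by $c$ of $\sigma(q,u(c)x)$, whenever both points lie in the conull set;
\item $\sigma(w\cdot(q,x))$ is the image of $\sigma(q,x)$ under multiplication by $e^{2T_w}$.
\end{enumerate}

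The translations preserving $\sigma(q,x)$ up to a scalar form a closed subgroup of $\R$. We claim that it is trivial almost everywhere. By (ii) it is dilated at every step, so Poincar\'e recurrence excludes non-zero discrete subgroups. If it is $\R$, then $\sigma=e^{\beta c}dc$, and recurrence forces $\beta=0$. If this occurs with positive probability, it occurs almost surely by ergodicity. Then almost every $\nu_q$ is $U$-invariant, and so is $\nu$. This proves the claim.

\smallskip
\noindent\textbf{Step 2: Construction of a good set.}
We may assume that $\phi_1$ and $\phi_2$ have different fixed points. Let $v_1,v_2,v_3$ be the words $112$, $121$, $211$. The maps $\phi_{v_1},\phi_{v_2},\phi_{v_3}$ have the same ratio and pairwise different translation parts.

For $t>0$ let $w(f,t)$ be the shortest initial word of $f$ with $T_w\ge t$. Every such word has $T_w\in[t,t+\max t_i)$, and a given past has only boundedly many initial segments with total time in this window. Consequently the law of $w(f,t)\cdot(q,x)$ under $\lambda\otimes\PP$ is at most $C\lambda$, with $C$ independent of $t$. The same holds, with a larger $C$, for the three words $w_a=w(v_af,t)$. For large $t$ these words differ only in their first three letters, and $T_{w_a}$ does not depend on $a$.

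By Lusin's theorem, choose a compact subset $K$ of the conull set, with $\lambda(K)$ close to one, on which $\sigma$ is continuous and has trivial stabilizer. The exponents on $V^0$ are less than $2-\eta$ for some $\eta>0$. Call $(q,x)$ \emph{$t$-good} if (ii) holds at $(q,x)$ for every word, and if
\begin{equation}\label{eq:good}
w_a\cdot(q,x)\in K\quad\text{and}\quad\|Dg_{w_a}|_{V_x^0}\|\le e^{(2-\eta)t}\qquad(a=1,2,3)
\end{equation}
for a set of $f$ of probability greater than $1/2$. If $\lambda(K)$ is close enough to one, Markov's inequality shows that the $t$-good points have measure greater than $1-\varepsilon$ for all large $t$. For $\delta=e^{-2t}$, let $A^\delta$ be the set of $x\in A$ such that $(q,x)$ is $t$-good for some $q$.

\smallskip
\noindent\textbf{Step 3: Drift.}
Suppose that the conclusion fails along a sequence $\delta\to0$. We omit the index of this sequence and pass to subsequences freely. We obtain $t$-good points $(q,x)$ and $(q',x')$ with
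\[
x'-x=\delta(Xx+v),\qquad X\in\mathfrak{gl}_2,\quad v\in V_x^0,
\]
where $v$ is bounded and $X\to X_\infty\notin\uu$. Both surfaces have area one, so $X_\infty$ has trace zero. The upper right entry $Q(s)$ of $u(s)X_\infty u(-s)$ is therefore a non-constant polynomial of degree at most two.

Choose $f$ such that \eqref{eq:good} holds at both points. We may assume that
\[
w_a\cdot(q,x)\to(q_a,y_a)\in K,\qquad \delta e^{2T_{w_a}}\to\theta>0,\qquad s_{w_a}\to s_a.
\]
Here $\theta$ does not depend on $a$, and $s_1,s_2,s_3$ are distinct.

The element $g_{w_a}$ maps the segment $[x,x']$ to a path which is straight in period coordinates. Its initial velocity is
\[
\delta\big(\operatorname{Ad}(g_{w_a})X\big)g_{w_a}x+\delta\,Dg_{w_a}v.
\]
The second term tends to zero by \eqref{eq:good}. By \eqref{eq:code}, the first tends to the initial velocity of the straight path $\tau\mapsto u(\tau\theta Q(s_a))y_a$. Straight paths depend continuously on their initial data, and the two pasts agree on longer and longer initial segments. Hence
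\[
w_a\cdot(q',x')\longrightarrow(q_a,y_a')\in K,\qquad y_a'=u(\theta Q(s_a))y_a.
\]

By (ii) and the continuity of $\sigma$ on $K$, neither $\sigma(q_a,y_a)$ nor $\sigma(q_a,y_a')$ depends on $a$. By (i), the former is the translate of the latter by $\theta Q(s_a)$, for each $a$. The three numbers $Q(s_a)$ are not all equal. So $\sigma(q_1,y_1)$ has non-trivial stabilizer, contrary to the choice of $K$.
\end{proof}

\begin{lem}\label{lem:tangent}
If $\nu$ is not $U$-invariant, then $r_x(Z_x)=r_x(V)$ for almost every $x\in A$.
\end{lem}

\begin{proof}
Fix $R$ and take $\varepsilon=e^{-R}\nu(A)$ in Proposition~\ref{prop:drift}. Partition $A$ into finitely many sets $E$, on each of which $Z_x$ is within $e^{-R}$ of a fixed subspace $Z_E$. For small $\delta$, the intersection of $A^\delta\cap E$ with a tile of $\delta\cP_{B_0}$ meets $O(1)$ tiles of $\delta\cP_{B_{Z_E,R}}$. The complement of $A^\delta$ contributes $O(1+Re^{-R})$ to the conditional entropy. By \eqref{eq:F}, $\int F_x(B_{Z_x,R})\,d\nu_A=O(1)$. Divide by $R$ and let $R\to\infty$.
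\end{proof}

\subsection{Dimension along horocycles}
Words of equal total time differ by elements of $U$. So whatever entropy is lost when words are applied to $\nu$ reappears as dimension along horocycles.

\begin{lem}\label{lem:horo}
$\displaystyle\int r_x(\uu x)\,d\nu_A\ge\dim\kappa-\frac h{2\chi}$.
\end{lem}

\begin{proof}
Denote the right side by $\alpha$. Let $N$ be large and put $n=\lceil N/2\chi\rceil$. Take $x$ with law $\nu_A$ and an independent word $w=f|n$. Put $y=u(s_w)x=a_{-T_w}g_wx$.

The mutual information $\sI(w;g_wx)$ is at most the mean relative entropy of $(g_w)_*\nu_A$ with respect to $\nu$. Also, $T_w$ takes only polynomially many values. By the $L^1$ ergodic theorem,
\[
\sI(w;y)\le\sH(T_w)-\log\nu(A)+\EE\sum_{j<n}J\circ\Theta^j=nh+o(n).
\]
By Fatou's lemma, the entropy of $s(f)$ at scale $e^{-N}$ is at least $N\dim\kappa-o(N)$. The same holds for $s_w$, because $|s(f)-s_w|=O(e^{-2T_w})$ and $2T_w/N\to1$ in $L^1$. Hence the entropy of $s_w$ at scale $e^{-N}$, conditioned on $y$, is at least $\alpha N-o(N)$.

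Fix $R$. Partition $A$ into finitely many sets $E$, on each of which $\uu x$ is within $e^{-R}$ of a fixed line $W_E$. Condition further on the set $E$ containing $x$, and on the element containing $s_w$ of a fixed partition of $\R$ into short intervals. This costs $O_R(1)$ in entropy. After conditioning, $x=u(-s_w)y$ lies on one horocycle arc in $O$. This arc is a straight segment, parametrized by $s_w$ in a uniformly bi-Lipschitz way.

We have thus written each $\nu_E$ as an average of probability measures $m$ carried by segments almost parallel to $W_E$. Averaging over $E$ as well,
\[
\EE\,\sH(m,e^{-N}B_0)\ge\alpha N-o(N).
\]
Each such $m$ satisfies $\sH(m,\delta B_{W_E,R})\le\sH(m,\delta B_0)+O(1)$. Conditional entropy is concave in the measure, so
\[
\EE\big[\sH(\nu_E,\delta e^{-R}B_0)-\sH(\nu_E,\delta B_{W_E,R})\big]\ge\EE\big[\sH(m,\delta e^{-R}B_0)-\sH(m,\delta B_0)\big]-O(1).
\]
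Average over $\delta=e^{-\tau}$ with $\tau\in[0,N]$. The right side telescopes, and its average is at least $\alpha R-O(1)-o(1)$ as $N\to\infty$. Therefore
\[
\int\big(RD(x)-F_x(B_{\uu x,R})\big)\,d\nu_A\ge\alpha R-O(1).
\]
Divide by $R$ and let $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}
Suppose that $\nu$ is not $U$-invariant. By Lemma~\ref{lem:tangent} and \eqref{eq:super}, we have $r_x(W)=r_x(W\cap Z_x)$ for every $W$. The line $\uu x$ has exponent $2$, and the splitting \eqref{eq:split} is invariant. So $V^{\le\tau}\cap Z_x=V^{\le\tau}\cap V_x^0$ for $\tau<2$. Using \eqref{eq:super} once more,
\[
\Psi=2\big(r_x(Z_x)-r_x(V_x^0)\big)+\Psi^0\ge2r_x(\uu x)+\Psi^0.
\]
Proposition~\ref{prop:ent}, Lemma~\ref{lem:horo} and \eqref{eq:psi0} now give
\[
h\le-2\chi\Big(\dim\kappa-\frac h{2\chi}\Big)+2\chi(k-1)(1-\dim\kappa).
\]
The entropy cancels, leaving $\dim\kappa\le(k-1)(1-\dim\kappa)$. This contradicts the assumption $\dim\kappa>1-1/k$. Hence $\nu$ is $U$-invariant.

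The measure in \eqref{eq:susp} now equals $\chi^{-1}\sum_ip_i\int_0^{t_i}(a_\tau)_*\nu\,d\tau$. It is invariant under $U$ and $\{a_t\}$, so by (A) it is a countable combination of affine measures $\nu_\cN$. Each $\nu_\cN$ is $U$-ergodic by Moore's theorem, and its set of $U$-generic points is $a_t$-invariant. Thus $\nu$-almost every point is $U$-generic for some $\nu_\cN$. By the ergodic theorem, $\nu$ is itself a combination of affine measures. Being an ergodic stationary measure, it equals one of them. \qed

\section{Proof of the Birkhoff genericity}\label{sec:birk}

Let $x$, $\cM$ and $\kappa$ be as in Theorem~\ref{thm:birk}, and consider the empirical measures $\nu_{f,n}=\frac1n\sum_{j<n}\delta_{x_j}$. Almost surely their weak$^*$ limits are stationary \cite[Lemma 3.2]{BQ3}. It remains to show that no mass escapes to infinity or accumulates on a smaller submanifold.

\subsection{Non-escape of mass}

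\begin{lem}\label{lem:tight}
Almost surely, the sequence $(\nu_{f,n})_n$ is tight.
\end{lem}

\begin{proof}
The support of $\kappa$ is uniformly perfect. Since $\kappa$ is doubling, it is therefore decaying: $\kappa(B(s,\varepsilon r))\le C\varepsilon^\alpha\kappa(B(s,r))$ for some $\alpha>0$, for $s$ in the support and $r$ bounded. Let $J_0$ be a compact interval containing the support and $[-1,1]$. Let $\ell(y)$ be the length of a shortest saddle connection on $y$.

The non-divergence theorem of Minsky and Weiss for decaying doubling measures \cite{MW1,MW2} provides $C,\gamma,\rho_0>0$ with the following property. Suppose that $\rho\le\rho_0$, and that $\sup_{s\in J_0}|a_tu(s)v|\ge\rho$ for the holonomy $v$ of every saddle connection on $y$. Then
\[
\kappa\{s:\ell(a_tu(s)y)<\varepsilon\}\le C(\varepsilon/\rho)^\gamma.
\]
The hypothesis always holds with $\rho=\min(\rho_0,e^t\ell(y))$. By \eqref{eq:code}, $g_{w(f,t)}$ differs from $a_tu(s(f))$ by a bounded factor on the left. So the proper function $\beta=\ell^{-\gamma/2}$ satisfies
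\[
\int\beta(g_{w(f,t)}y)\,d\PP(f)\le C'e^{-\gamma t/2}\beta(y)+C'.
\]

Fix $t$ with $C'e^{-\gamma t/2}<1$. By \cite[Proposition 3.9]{BQ3}, the walk with independent increments $g_{w(f,t)}$ almost surely has tight empirical measures. This walk is the original one observed at times with bounded gaps, which proves the lemma.
\end{proof}

\subsection{Non-concentration on smaller submanifolds}

\begin{lem}\label{lem:avoid}
Let $\cN$ be an affine invariant submanifold not containing $x$. Almost surely, every limit of $(\nu_{f,n})_n$ gives zero mass to $\cN$.
\end{lem}

\begin{proof}
By induction on the dimension and Lemma~\ref{lem:tight}, the empirical measures are almost surely tight in $\cH\setminus(\cN\setminus\cN^\circ)$. Let $\widehat\cH$ be the real blow-up of this manifold along $\cN^\circ$. It is the union of $\cH\setminus\cN$ and the projectivized normal bundle $\mathcal E$ of $\cN^\circ$. The group $G$ acts continuously on $\widehat\cH$, and the empirical measures are tight there too.

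Let $d(y)$ be the minimum of $1$ and the distance from $y$ to $\cN$, for the Finsler metric given by (C). Each $g_i$ is bi-Lipschitz and preserves $\cN$. So the function $c_i(y)=\log(d(g_iy)/d(y))$ is bounded. It extends continuously to $\mathcal E$, where it is the logarithm of the factor by which $g_i$ stretches a normal vector. By the law of large numbers for martingale differences, almost surely every limit $\hat\nu=\lim\nu_{f,n_j}$ on $\widehat\cH$ is stationary and satisfies
\begin{equation}\label{eq:neg}
\int\sum_ip_ic_i\,d\hat\nu=\lim_j\frac1{n_j}\log\frac{d(x_{n_j})}{d(x)}\le0.
\end{equation}

The restrictions of $\hat\nu$ to $\cH\setminus\cN$ and to $\mathcal E$ are both stationary. The first contributes zero to the integral, because the cocycle is a bounded coboundary there. The second contributes the mean growth rate of normal vectors.

The normal space is $\R^2\otimes(H^0/T^0)$, where $T^0$ refers to $\cN$. A non-zero normal vector $(\alpha,\beta)$ satisfies $\alpha+s\beta\ne0$ for $\kappa$-almost every $s$. Its exponent is then at least one plus the smallest exponent on $H^0$. This is positive, by the observation following \eqref{eq:susp}. So \eqref{eq:neg} forces $\hat\nu(\mathcal E)=0$.
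\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birk}]
There are countably many proper affine invariant submanifolds of $\cM$, and none contains $x$. By Theorem~\ref{thm:class} and the last two lemmas,
\begin{equation}\label{eq:equi}
\nu_{f,n}\longrightarrow\nu_\cM\quad\text{almost surely}.
\end{equation}
For each word $w$, the event that $f^{(j)}$ begins with $w$ is independent of $f|j$. The martingale law of large numbers then shows that $(x_j,f^{(j)})$ almost surely equidistributes for $\nu_\cM\otimes\PP$.

Given $\psi\in C_c(\cH)$, put $\widetilde\psi(y,f)=\int_0^{t_{f_1}}\psi(a_\tau u(s(f))y)\,d\tau$. This function is continuous and compactly supported. By \eqref{eq:code},
\[
\frac1n\int_0^{T_{f|n}}\psi\big(a_tu(s(f))x\big)\,dt=\frac1n\sum_{j<n}\widetilde\psi(x_j,f^{(j)})\longrightarrow\chi\int\psi\,d\nu_\cM.
\]
Since $T_{f|n}/n\to\chi$ and $s(f)$ has law $\kappa$, the theorem follows.
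\end{proof}

\section{Proof of the Oseledets genericity}\label{sec:osel}

\begin{proof}[Proof of Theorem~\ref{thm:osel}]
As in \cite{CE,FSU}, it suffices to identify the growth of the norm on exterior powers. By (E), we may work with a continuous invariant subbundle $\mathcal V$ over $\cM^\circ$ which has no proper non-zero measurable invariant subbundle. Let $\lambda_1$ be its top exponent for $\nu_\cM$. By \eqref{eq:code}, it is enough to show that each non-zero $v\in\mathcal V_x$ almost surely has exponent $\lambda_1$ along the walk.

\smallskip
\noindent\textbf{Step 1: No vector is almost surely slow.}
Let $\mathcal V'_y$ be the subspace of vectors in $\mathcal V_y$ whose upper exponent along $a_tu(s)y$ is less than $\lambda_1$ for $\kappa$-almost every $s$. Define $\mathcal V''_y$ in the same way using Lebesgue measure.

For $g\in G$, the ray $a_tu(s)g$ stays at bounded distance from a ray $a_tu(s')$, where $s'$ is a M\"obius function of $s$. Hence $\mathcal V''$ is $G$-invariant. It is proper by the Oseledets theorem, so $\mathcal V''=0$ almost everywhere.

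Self-similarity gives $\mathcal V'_y\subset\mathcal V'_{g_iy}$. Since $g_i$ preserves $\nu_\cM$, equality holds almost everywhere. The elements of $G$ preserving a measurable subbundle form a closed subgroup. The stabilizer of $\mathcal V'$ contains the commutator of $g_1$ and $g_2$, which is a non-trivial element of $U$. It also contains the conjugates of this commutator by powers of $g_1$, which come arbitrarily close to the identity. So it contains $U$.

It follows that a vector of $\mathcal V'_y$ is slow along $a_tu(s+c)y$ for Lebesgue almost every $c$ and $\kappa$-almost every $s$. By Fubini's theorem, $\mathcal V'\subset\mathcal V''=0$ almost everywhere.

\smallskip
\noindent\textbf{Step 2: Stationary measures on the projective bundle.}
The closed group generated by the $g_i$ contains $U$, so $\nu_\cM$ is an ergodic stationary measure. Let $\hat\nu$ be an ergodic stationary measure on the projectivization of $\mathcal V$ which projects to $\nu_\cM$. The exponent of a vector is $\hat\nu\otimes\PP$-almost surely constant, and is at most $\lambda_1$. By Step 1 it equals $\lambda_1$. By ergodic decomposition, the mean logarithmic growth of the Hodge norm in one step is $\chi\lambda_1$ for every stationary lift of $\nu_\cM$.

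\smallskip
\noindent\textbf{Step 3: Final argument.}
Start the walk on the projective bundle at $(x,[v])$. By \eqref{eq:equi}, almost surely its empirical measures are tight, and all their limits are stationary lifts of $\nu_\cM$. The logarithmic growth in one step is bounded and continuous. By Step 2 and the martingale law of large numbers, $\frac1n\log\|v\|_{x_n}\to\chi\lambda_1$ almost surely.
\end{proof}

\end{document}
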